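\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\dd}{{\sf d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\diam}{{\rm diam}}

\begin{document}

\title{A majorizing measure theorem for martingales, with applications to high dimensional inference}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the lower bound in Talagrand's majorizing measure theorem holds for martingales. If the quadratic variations of the differences within a family of continuous martingales dominate the square of a deterministic metric, then the expected maximum is at least a universal constant times the $\gamma_2$ functional of that metric. The quadratic variations need not concentrate or be bounded above, and nothing depends on the dimension. We deduce a Sudakov--Fernique inequality and a Gaussian lower bound in convex order, both up to a universal constant. For martingales with jumps we prove a version with a Bernstein-type remainder, and a two-sided comparison with Bernoulli processes that has no remainder.

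As an application, bootstrap critical values for the maximum of a $d$-dimensional martingale of length $n$ have the correct order for $d$ as large as $e^{cn}$, provided the quadratic variation is comparable to a deterministic matrix. No central limit theorem holds in this range. We also obtain a lower bound for the confidence radii of context tree estimators.
\end{abstract}

\section{Introduction}

Simultaneous inference and penalty selection with dependent data often come down to the size of the largest of many martingales. For sums of independent vectors, this size is well described by a Gaussian vector with the same covariance, even in very high dimension \cite{CCK,CCKK}. Belloni and Oliveira \cite{BO} carried this principle over to martingales and used it to tune context tree estimators; see \cite{CMU,SS} for later developments. These approximations need a nearly deterministic quadratic variation. Su and Sun \cite{SS} recently showed that this is unavoidable. For bounded increments and identity covariance, the central limit theorem over rectangles holds uniformly exactly when $\log d=o(n^{1/3})$ and the entrywise error of the quadratic variation is $o(1/\log d)$.

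This leaves open whether Gaussian geometry still governs the size of a martingale maximum when there is no limit theorem. Our first contribution is to show that it does, up to universal constants, whenever the quadratic variation is comparable to a deterministic one. Our second contribution is to apply this to bootstrap critical values and to variable length Markov chains (VLMC).

\subsection{Suprema of martingales}

For a centered Gaussian process $(Z_t)_{t\in T}$ with canonical metric $\dd$, the Fernique--Talagrand theorem \cite{T87,T14} says that $\E\max_tZ_t$ has the order of the chaining functional $\gamma_2(T,\dd)$. The upper bound uses only tail estimates for pairs of points, so it extends readily to martingales; see \cite{Dirksen,BDR,CvW} for bounds of this kind. In Section \ref{sec:main} we extend the lower bound. For continuous martingales $M(t)$ started at zero, the result is
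\begin{equation}\label{eq:intro}
\langle M(s)-M(t)\rangle_\infty\ge \dd(s,t)^2\ \mbox{ for all }s,t\quad\Longrightarrow\quad \E\max_{t\in T}M_\infty(t)\ge \frac1L\,\gamma_2(T,\dd),
\end{equation}
with $L$ universal. We have not found even the single-scale case of (\ref{eq:intro}), a Sudakov minoration for martingales, in the literature.

The classical proof rests on Gaussian comparison and concentration, and neither is available here. Conditioning on the quadratic variation destroys the martingale property. Adding noise, as in \cite{BO}, can raise a random quadratic variation to a deterministic value, but it cannot lower it. Decoupling compares a martingale with a Gaussian vector having the realized covariance, but it works only in UMD spaces \cite{Y}, and for the maximum norm it can lose a factor $\sqrt{\log|T|}$ (Remark \ref{rem:garling}). Several new proofs and extensions of Talagrand's theorem and of the Bernoulli theorem of Bednorz and Lata{\l}a \cite{BL} have appeared recently \cite{Liu,Zadik,PZ,LZ,BMM,BMM2}. To our knowledge, none of them allows coefficients that adapt to the noise.

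Our proof is pathwise. We construct one auxiliary martingale $Y$ such that $\max_tM(t)-Y$ is large almost surely. Here is a sketch at a single scale. Given continuous martingales $M^1,\dots,M^m$, let
\[
p_i=\frac1m\exp\Big\{\lambda(M^i-Y)-\frac{\lambda^2}{2}\langle M^i-Y\rangle\Big\},\qquad dY=\sum_ip_i\,dM^i .
\]
The weights $p_i$ sum to one at all times. If the $M^i$ end up far apart in quadratic variation, then all but one are far from $Y$. The weights can then sum to one only if some $M^i-Y$ is large. We show that this step can be iterated over all scales, and that it survives arbitrary jumps.

Exponential weights with a second-order correction come from online learning \cite{GSvE,W}, as does their use along a hierarchy \cite{CBL}. Pathwise proofs of martingale inequalities appear in \cite{BS,RS}. We also use Talagrand's partitioning theorem and truncated distances \cite{T14}, and Liu's lifting argument \cite{Liu}, which van Handel \cite{vH} used to obtain upper bounds in convex order.

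\subsection{Critical values and context trees}

Section \ref{sec:max} gives matching upper and lower bounds, with high probability, for the maximum of a $d$-dimensional martingale. The quadratic variation may fluctuate by a constant factor, and $\log d$ may be proportional to $n$. It follows that the multiplier bootstrap of \cite{BO} is accurate up to a constant factor in this range. We do not claim exact coverage. Section \ref{sec:vlmc} shows that, on a tree with polynomially many well-visited leaves, no calibration can improve on concentration-based radii by more than a constant factor.

\subsection{Organization}

Section \ref{sec:main} states the majorizing measure theorem and the comparisons with Gaussian and Bernoulli processes. Sections \ref{sec:max} and \ref{sec:vlmc} contain the applications. All proofs are in the appendices, and the central argument is in Appendix \ref{app:main}.

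\subsection{Notation}

The index set $T$ is finite. For each $t\in T$, $M(t)=(M_k(t))_{k=0}^n$ is an integrable real martingale with increments $\xi_k(t)$, relative to a common filtration $(\mathcal F_k)$. All martingales start at zero, and $\E_{k-1}=\E[\,\cdot\mid\mathcal F_{k-1}]$. For a martingale $X$ with increments $x_k$ and $\sigma\in[0,\infty]$, put
\[
D_\sigma(X)^2:=\frac12\sum_{k=1}^n\Big\{x_k^2\wedge\sigma^2+\E_{k-1}[x_k^2\wedge\sigma^2]\Big\},\qquad D_\sigma(s,t):=D_\sigma(M(s)-M(t)).
\]
Thus $D_\infty^2$ is the average of the realized and the predictable quadratic variation. The random quantity $D_\sigma$ is nondecreasing in $\sigma$ and satisfies the triangle inequality.

Metrics may vanish off the diagonal. An increasing sequence $(\mathcal A_j)_{j\ge0}$ of partitions of $T$ is admissible if $|\mathcal A_0|=1$ and $|\mathcal A_j|\le2^{2^j}$. With $A_j(t)$ the cell containing $t$,
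\[
\gamma_q(T,\dd):=\min_{(\mathcal A_j)}\max_{t\in T}\sum_{j\ge0}2^{j/q}\,\diam_\dd(A_j(t)).
\]
The letter $L$ denotes a universal constant that may change at each occurrence. We use two elementary facts. If $\rho\le b$, then $\gamma_1(T,\rho)\le Lb\log|T|$. If $\dd\ge a$ off the diagonal, then $\gamma_2(T,\dd)\ge a\sqrt{\log|T|}/L$.

\section{Majorizing measures for martingales}\label{sec:main}

Our only hypothesis is a lower bound on the variation of each difference $M(s)-M(t)$.

\begin{assumption}\label{ass:A}
There are deterministic metrics $\dd,\rho$ on $T$ and an event $\Omega_0$ of positive probability on which
\[
D_{\rho(s,t)}(s,t)\ge\dd(s,t)\quad\mbox{for all }s,t\in T.
\]
\end{assumption}

The metric $\rho$ is a truncation level that we are free to choose. If $|\xi_k(s)-\xi_k(t)|\le\rho(s,t)$, the truncation has no effect. In that case it suffices that either the realized or the predictable quadratic variation of $M(s)-M(t)$ be at least $2\dd(s,t)^2$.

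\begin{theorem}[Majorizing measure theorem for martingales]\label{thm:main}
Under Assumption \ref{ass:A} there is a martingale $Y$ such that, almost surely,
\[
\max_{t\in T}M_n(t)\ \ge\ Y_n+\Big\{\frac1L\gamma_2(T,\dd)-\gamma_1(T,\rho)\Big\}\one_{\Omega_0}.
\]
In particular, $\E\max_{t}M_n(t)\ge\P(\Omega_0)\{\gamma_2(T,\dd)/L-\gamma_1(T,\rho)\}$.
\end{theorem}

This is a converse to the usual chaining bound. When $\dd^2$ bounds the predictable variations from above and $\rho$ bounds the jumps, that bound reads $\E\max_tM_n(t)\le L\{\gamma_2(T,\dd)+\gamma_1(T,\rho)\}$. The $\gamma_1$ term in Theorem \ref{thm:main} cannot be dropped, as one sees by taking $n=1$ and independent signs $M_1(t)$. It disappears when there are no jumps.

\begin{corollary}[Continuous martingales]\label{cor:cont}
Let $(M_u(t))_{u\ge0}$, $t\in T$, be continuous, uniformly integrable martingales. For every metric $\dd$ on $T$,
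\[
\E\max_{t\in T}M_\infty(t)\ge\frac1L\,\gamma_2(T,\dd)\ \P\Big(\langle M(s)-M(t)\rangle_\infty\ge\dd(s,t)^2\mbox{ for all }s,t\Big).
\]
\end{corollary}

Wiener integrals of deterministic functions give back Talagrand's theorem. More generally, if $\langle M(s)-M(t)\rangle_\infty$ lies between $\dd(s,t)^2$ and $K^2\dd(s,t)^2$, then the expected maximum lies between $\gamma_2(T,\dd)/L$ and $LK\gamma_2(T,\dd)$.

\begin{remark}[The metric must be deterministic]\label{rem:garling}
One cannot use the realized metric $D_\infty$ in place of $\dd$. The following example is in the spirit of Garling \cite{G}. Let $T=\{-1,1\}^n$, let $\varepsilon_k$ be independent signs, and set $\xi_k(t)=\varepsilon_kt_k\one\{t_i=\varepsilon_i\mbox{ for all }i<k\}$. Then $\max_tM_n(t)=n$ and $\max_t(-M_n(t))=1$. For independent standard Gaussians $g_k$, the process $\sum_kg_k\xi_k(t)$ takes the values $g_1+\dots+g_{k-1}-g_k$ for $k\le n$, and $g_1+\dots+g_n$. Hence $\gamma_2(T,D_\infty)$ has order $\sqrt n$ on every path, for both $M$ and $-M$.
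\end{remark}

With an upper bound on the variation of each single martingale, the lower bound also holds with high probability.

\begin{theorem}[Lower tail]\label{thm:tail}
Suppose that $|\xi_k(t)|\le b$ for all $k,t$, where $b>0$. Suppose that on an event $\Omega_0$ we have $D_\infty(s,t)\ge\dd(s,t)$ and $D_\infty(M(t))\le\nu$ for all $s,t$. Then for every $x>0$, with probability at least $\P(\Omega_0)-e^{-x}$, the event $\Omega_0$ occurs and
\[
\max_{t\in T}M_n(t)\ge\frac1L\gamma_2(T,\dd)-L\big\{\nu\sqrt x+b(x+\log|T|)\big\}.
\]
\end{theorem}

\subsection{Comparison with Gaussian processes}

The next result is a Sudakov--Fernique inequality, up to a constant, in which the larger process is a martingale.

\begin{theorem}\label{thm:gauss}
Let $(Z_t)_{t\in T}$ be a centered Gaussian process and let $\theta\in\R^T$.

(i) If $D_b(s,t)^2\ge\E(Z_s-Z_t)^2$ almost surely for all $s,t$, then
\[
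\E\max_t\{\theta_t+M_n(t)\}\ge\E\max_t\{\theta_t+Z_t/L\}-Lb\log|T|.
\]

(ii) In the setting of Corollary \ref{cor:cont}, if $\langle M(s)-M(t)\rangle_\infty\ge\E(Z_s-Z_t)^2$ almost surely for all $s,t$, then
\[
\E\max_t\{\theta_t+M_\infty(t)\}\ge\E\max_t\{\theta_t+Z_t/L\}.
\]

(iii) Let $M$ be a continuous, uniformly integrable martingale in $\R^d$ with $\langle M\rangle_\infty\succeq V$ almost surely, where $V\succeq0$ is deterministic. Then $\E f(M_\infty)\ge\E f(N(0,V)/L)$ for every convex $f:\R^d\to\R$.
\end{theorem}

Part (iii) applies to every norm on $\R^d$ with the same constant, so no UMD property is involved. It is a counterpart, from below, of the subgaussian comparison theorem in \cite{vH}. We do not know whether (ii) and (iii) hold with $L=1$.

\subsection{Comparison with Bernoulli processes}

When jumps matter, the natural reference is a Bernoulli process, and the remainder term can be removed. Let $T\subset\R^I$ with $I$ finite, let $\varepsilon_i$ be independent signs, and put
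\[
R_t:=\sum_{i\in I}t_i\varepsilon_i,\qquad \dd_\sigma(s,t)^2:=\sum_{i\in I}(s_i-t_i)^2\wedge\sigma^2 .
\]

\begin{theorem}\label{thm:bern}
Let $\theta\in\R^T$.

(i) If $D_\sigma\ge\dd_\sigma$ almost surely for all $\sigma>0$, then $\E\max_t\{\theta_t+M_n(t)\}\ge\E\max_t\{\theta_t+R_t/L\}$.

(ii) If $D_\sigma\le\dd_\sigma$ almost surely for all $\sigma>0$, then $\E\max_t\{\theta_t+M_n(t)\}\le\E\max_t\{\theta_t+LR_t\}$.
\end{theorem}

The hypotheses concern one pair $s,t$ at a time and ignore the order of the increments. In particular, the time indices need not correspond to the coordinates $i\in I$. Theorem \ref{thm:bern} transfers the characterization of $\E\max_tR_t$ in \cite{BL} to every martingale family whose truncated variations are comparable to those of $R$. Its proof does not use \cite{BL}.

\section{The maximum of a multivariate martingale}\label{sec:max}

Let $M_n=\sum_{k\le n}\xi_k$ be a martingale in $\R^d$ with $\|\xi_k\|_\infty\le b$. Write $V_n=\sum_k\E_{k-1}[\xi_k\xi_k']$ and $W_n=\sum_k\xi_k\xi_k'$. Let $\mathcal U$ be the set of vectors $\pm e_i$ and $\pm e_i\pm e_j$.

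\begin{assumption}\label{ass:B}
There are a deterministic matrix $V\succeq0$ and constants $K\ge1$, $\zeta\ge0$ such that, with probability at least $1-\alpha$, both $Q=V_n$ and $Q=W_n$ satisfy
\begin{equation}\label{eq:comp}
K^{-2}u'Vu-\zeta^2\le u'Qu\le K^2u'Vu+\zeta^2\quad\mbox{for all }u\in\mathcal U.
\end{equation}
\end{assumption}

Condition (\ref{eq:comp}) involves two coordinates at a time. It holds with $K=1$ if the entries of $Q-V$ are at most $\zeta^2/4$ in absolute value. Define
\[
\Gamma:=\E\|N(0,V)\|_\infty,\quad \bar\sigma^2:=\max_jV_{jj},\quad r(x):=K\bar\sigma\sqrt x+\zeta\sqrt{x+\log(2d)}+b\{x+\log(2d)\}.
\]

\begin{theorem}\label{thm:max}
Under Assumption \ref{ass:B}, for every $x\ge1$, with probability at least $1-\alpha-2e^{-x}$,
\[
\frac{\Gamma}{LK}-Lr(x)\le\|M_n\|_\infty\le LK\Gamma+Lr(x).
\]
\end{theorem}

The upper bound is standard chaining, and the lower bound is the new part.

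\subsection{Critical values for many means}

Let ${\rm cv}(\delta)$ be the $(1-\delta)$-quantile of $\|M_n\|_\infty$. Let $\widehat{\rm cv}(\delta)$ be the conditional $(1-\delta)$-quantile of $\|\sum_kg_k\xi_k\|_\infty$ given the data, where the $g_k$ are independent standard Gaussian multipliers.

\begin{corollary}\label{cor:boot}
There is a universal $L_0$ with the following property. Suppose that Assumption \ref{ass:B} holds, that $4\alpha\le\delta\le1/2$, and that $\Gamma\ge L_0K\,r(\log(4/\delta))$. Then, with probability at least $1-\alpha$, both ${\rm cv}(\delta)$ and $\widehat{\rm cv}(\delta)$ lie in $[\Gamma/(LK),\,LK\Gamma]$.
\end{corollary}

The same proof covers a bootstrap based on any estimated covariance that satisfies (\ref{eq:comp}). For an example, suppose we observe $\mu+X_k$, $k\le n$, where the $X_k$ are martingale differences with $\|X_k\|_\infty\le B$. Take $\xi_k=X_k/\sqrt n$, so that ${\rm cv}(\delta)/\sqrt n$ is the smallest common half-width of valid simultaneous intervals around the sample means. Fix $B$, $K$ and $\delta$, and let $V$ be a correlation matrix with off-diagonal entries bounded away from one. Then $\Gamma$ has order $\sqrt{\log d}$. The condition on $\Gamma$ holds once $d$ is large and both $\zeta$ and $(\log d)/n$ are below a small constant. The range $\log d\le cn$ is optimal in order, because $\|M_n\|_\infty\le B\sqrt n$.

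\section{Confidence radii in VLMC estimators}\label{sec:vlmc}

Let $X_1,\dots,X_n$ be any process on a finite alphabet. Fix a symbol $a$ and let $p_k=\P(X_k=a\mid X_1^{k-1})$. For a string $w$, let $N(w)$ count the times $k\le n$ at which $w$ is a suffix of $X_1^{k-1}$. Let $\hat p(a|w)$ and $\bar p(a|w)$ be the averages of $\one\{X_k=a\}$ and of $p_k$ over those times. The estimators of \cite{BO17,BO} need radii that bound $|\hat p(a|w)-\bar p(a|w)|$ simultaneously over a tree.

\begin{theorem}\label{thm:vlmc}
Let $\mathcal W$ be a set of $m\ge2$ strings, none a suffix of another. Suppose that, with probability at least $1-\alpha$, we have $p_k(1-p_k)\ge\eta>0$ for all $k$, and $n_w\le N(w)\le Kn_w$ for all $w\in\mathcal W$, where the $n_w$ are deterministic. There is $c=c(\eta,K)>0$ such that, if $\min_wn_w\ge c^{-1}\log m$, then
\[
\P\Big(\max_{w\in\mathcal W}\sqrt{N(w)}\,|\hat p(a|w)-\bar p(a|w)|\ge c\sqrt{\log m}\Big)\ge1-\alpha-m^{-c}.
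\]
\end{theorem}

No stationarity, mixing or continuity is assumed. Valid radii of the form ${\rm cv}/\sqrt{N(w)}$ must therefore have ${\rm cv}$ of order at least $\sqrt{\log m}$, even if ${\rm cv}$ depends on the data. The concentration-based choice in \cite{BO17} has order $\sqrt{\log n}$. So when $m$ is a power of $n$, the bootstrap can gain at most a constant factor. The simulations in \cite{BO} report a gain of about three.

\appendix

\section{Proof of the majorizing measure theorem and its consequences}\label{app:main}

We first merge several martingales into one. This yields a growth property for a pathwise functional of subsets of $T$, to which we apply Talagrand's partitioning theorem.

\subsection{Aggregation}

For $\sigma>0$ let $h_\sigma(x):=\sup_{|u|\le1}(ux-\sigma u^2/2)$ be the Huber function. It equals $x^2/(2\sigma)$ for $|x|\le\sigma$ and $|x|-\sigma/2$ otherwise. For a martingale $X$ with increments $x_k$, define
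\[
H_\sigma(X):=\frac1{64}\sum_{k=1}^n\big\{h_\sigma(x_k)+\E_{k-1}h_\sigma(x_k)\big\},
\]
which is nonincreasing in $\sigma$. The definition of $h_\sigma$ gives $h_{2\sigma}(x+y)\le h_\sigma(x)+h_\sigma(y)$. Also, $h_{2\sigma}(x)-h_{4\sigma}(x)$ is nondecreasing in $|x|$ and equals $x^2/(8\sigma)$ for $|x|\le\sigma$. Hence, for martingales $X$ and $X'$,
\begin{equation}\label{eq:huber}
H_\sigma(X)+H_\sigma(X')\ \ge\ H_{2\sigma}(X+X')\ \ge\ H_{4\sigma}(X+X')+\frac{D_\sigma(X+X')^2}{256\,\sigma}.
\end{equation}

\begin{lemma}[Aggregation]\label{lem:agg}
Given martingales $X^1,\dots,X^m$ and $\sigma>0$, there is a martingale $Y$ such that, almost surely,
\[
\frac1m\sum_{i=1}^m\exp\Big\{\frac{X^i_n-Y_n-H_\sigma(X^i-Y)}{\sigma}\Big\}\ge1 .
\]
If the increments of the $X^i$ are bounded by $B$, those of $Y$ are bounded by $B+B^2/(16\sigma)$.
\end{lemma}

\begin{proof}
By scaling take $\sigma=1$, and write $h=h_1$ and $\psi=h'$. We define $Y$ one step at a time, so that the left side, computed up to time $k$, is nondecreasing in $k$. At time zero it equals one.

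Let $p_1,\dots,p_m$ be the summands at time $k-1$, normalized to sum to one. They are $\mathcal F_{k-1}$-measurable. Let $x_i$ be the $k$th increment of $X^i$, and let $z$ be the smallest minimizer of $\sum_ip_ih(x_i-z)$. With $\psi_i=\psi(x_i-z)$ we have $\sum_ip_i\psi_i=0$. Set
\[
\bar x=\sum_ip_ix_i,\qquad v=\sum_ip_ih(x_i-z),\qquad \bar v=\E_{k-1}v,\qquad y=\bar x+\frac{v-\bar v}{8}.
\]
Since $0\le v\le\sum_ip_ih(x_i)$, the variable $y$ is integrable and $\E_{k-1}y=0$. We take it as the $k$th increment of $Y$. If $|x_i|\le B$, then $v,\bar v\in[0,B^2/2]$, which gives the last assertion.

Put $g_i=\{h(x_i-y)+\E_{k-1}h(x_i-y)\}/64$. We must show that $\sum_ip_ie^{x_i-y-g_i}\ge1$. The numbers $q_i=p_i(1+\psi_i/2)$ form a probability vector with $q_i\le\frac32p_i$, and
\[
\sum_iq_ix_i=\bar x+\frac12\sum_ip_i\psi_i\,(x_i-z),\qquad \sum_iq_i\log\frac{q_i}{p_i}\le\frac12\sum_iq_i\psi_i=\frac14\sum_ip_i\psi_i^2 .
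\]
Since $u\psi(u)\ge\max\{\psi(u)^2,h(u)\}$, Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\log\sum_ip_ie^{x_i-y-g_i}\ge\sum_iq_i\Big(x_i-y-g_i-\log\frac{q_i}{p_i}\Big)\ge\frac{v+\bar v}{8}-\frac32\sum_ip_ig_i .
\end{equation}
The function $h$ is $1$-Lipschitz and satisfies $h(u+u')\le2h(u)+2h(u')$. By convexity, $h(\bar x-z)\le v$. Therefore
\[
\sum_ip_ih(x_i-y)\le\sum_ip_ih(x_i-\bar x)+\frac{v+\bar v}8\le4v+\frac{v+\bar v}{8}.
\]
Adding to this inequality its conditional expectation gives $\sum_ip_ig_i\le5(v+\bar v)/64$. So the right side of (\ref{eq:jensen}) is nonnegative.
\end{proof}

\subsection{The growth property}

Fix an event $\Omega_0$ of positive probability. For nonempty $A\subset T$ and $\sigma>0$, let $F_\sigma(A)$ be the supremum of the real numbers $v$ for which some martingale $Y$ satisfies
\begin{equation}\label{eq:F}
\max_{t\in A}\big\{M_n(t)-Y_n-H_\sigma(M(t)-Y)\big\}\ge v\one_{\Omega_0}\quad\mbox{almost surely}.
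\end{equation}
Taking $Y=M(t)$ shows that $F_\sigma(A)\ge0$. Taking expectations shows that $\P(\Omega_0)F_\sigma(A)\le\E\max_{t\in A}M_n(t)$. We set $F_0=0$. Then $F_\sigma(A)$ is nondecreasing in both $A$ and $\sigma$.

\begin{lemma}[Growth]\label{lem:growth}
Let $m\ge2$, $\sigma>0$, and let $S_1,\dots,S_m\subset T$ be nonempty. Suppose that, on $\Omega_0$, we have $D_\sigma(s,t)\ge32\sigma\sqrt{\log m}$ whenever $s\in S_i$, $t\in S_l$ and $i\ne l$. Then
\[
F_{4\sigma}\Big(\bigcup_iS_i\Big)\ge\min_iF_\sigma(S_i)+\frac\sigma3\log m .
\]
\end{lemma}

\begin{proof}
Take $v<\min_iF_\sigma(S_i)$. Let $Y^i$ satisfy (\ref{eq:F}) for $S_i$, and let $t_i\in S_i$ be a random point attaining the maximum. Let $Y$ be given by Lemma \ref{lem:agg} for $Y^1,\dots,Y^m$. Put $D_i=D_\sigma(M(t_i)-Y)$, meaning $D_\sigma(M(t)-Y)$ evaluated at $t=t_i$, and
\[
U:=\max_{t\in\bigcup_iS_i}\big\{M_n(t)-Y_n-H_{4\sigma}(M(t)-Y)\big\}-v\one_{\Omega_0}.
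\]
Apply (\ref{eq:huber}) to $M(t)-Y^i$ and $Y^i-Y$ for every $t$, and then set $t=t_i$. This gives
\[
U\ge Y^i_n-Y_n-H_\sigma(Y^i-Y)+\frac{D_i^2}{256\sigma}\quad\mbox{for every }i.
\]
By Lemma \ref{lem:agg},
\[
e^{-U/\sigma}\le\frac1m\sum_i\exp\Big(-\frac{D_i^2}{256\sigma^2}\Big).
\]
In particular $U\ge0$ almost surely. On $\Omega_0$, the triangle inequality shows that $D_i\ge16\sigma\sqrt{\log m}$ for all but at most one $i$. There the right side is at most $2/m-1/m^2\le m^{-1/3}$. Thus $U\ge\frac\sigma3(\log m)\one_{\Omega_0}$, as required.
\end{proof}

\subsection{The full Theorem \ref{thm:main}}

We use the following form of Talagrand's partitioning theorem \cite[Theorem 2.3.16]{T14}. Let $\Psi_j(A)\ge0$, for $j\ge0$ and $A\subset T$, be nondecreasing in $A$ and nonincreasing in $j$. Suppose that
\begin{equation}\label{eq:tal}
\Psi_j\Big(\bigcup_iS_i\Big)\ge c^*a2^{j/2}+\min_i\Psi_{j+1}(S_i)
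\end{equation}
for every $j\ge0$, every $a>0$, and every family of $2^{2^{j+1}}$ nonempty sets $S_i$ that lie in $\dd$-balls of radius $a/16$ whose centers are at least $a$ apart. Then $\gamma_2(T,\dd)\le L\Psi_0(T)/c^*+L\,\diam_\dd(T)$.

\begin{proposition}\label{prop:F}
Under Assumption \ref{ass:A}, with $\Delta=\diam_\dd(T)$, for every $\sigma>0$,
\[
\gamma_2(T,\dd)\le L\big\{F_\sigma(T)+\gamma_1(T,\rho)+\Delta^2/\sigma\big\}.
\]
\end{proposition}

\begin{proof}
We may assume that $\Delta>0$ and, after discarding points, that $\dd$ is positive off the diagonal. Let $(\mathcal A_j)$ attain $\gamma_1(T,\rho)$ and set $\mathcal A_{-1}=\{T\}$. For $B\in\mathcal A_j$ let $G_j(B)=\max_{t\in B}\sum_{l\ge j}2^l\diam_\rho(A_l(t))$. For nonempty $A$ put $\sigma_j(A)=\min\{\sigma,2^{-j/2}\diam_\dd(A)/8\}$ and
\[
\Psi_j(A):=\max_{B\in\mathcal A_{j-1},\,B\cap A\ne\emptyset}\Big\{F_{\sigma_j(A)}(A\cap B)+G_{j-1}(B)+\frac{\diam_\dd(A)^2}{\sigma}\Big\}.
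\]
With $\Psi_j(\emptyset)=0$, these functionals have the required monotonicity. We check (\ref{eq:tal}) with $c^*=1/300$.

Let $S=\bigcup_iS_i$ and $\tau=2^{-j/2}a/64$. Each $S_i$ has diameter at most $a/8$, and distinct sets are at least $7a/8$ apart. By the pigeonhole principle, one cell $B\in\mathcal A_j$ attains the maximum in $\Psi_{j+1}(S_i)$ for at least $m=2^{2^j}$ indices $i$. Keep $m$ such indices, and let $B'\in\mathcal A_{j-1}$ contain $B$. Use $B'$ in the definition of $\Psi_j(S)$. Each of the three resulting terms is at least the corresponding term of $\Psi_{j+1}(S_i)$, for every kept $i$. It remains to find a gain in one term for one such $i$.

\begin{itemize}
\item If $4\tau>\sigma$, the third term gains at least $3a^2/(4\sigma)\ge12a2^{j/2}$.
\item If $\diam_\rho(B')>\tau$, the second term gains at least $2^{j-1}\tau=a2^{j/2}/128$.
\item Otherwise, $\sigma_j(S)\ge4\tau$ and $\sigma_{j+1}(S_i)\le\tau$. For $s,t$ in different sets $S_i\cap B$, Assumption \ref{ass:A} gives $D_\tau(s,t)\ge7a/8\ge32\tau\sqrt{\log m}$ on $\Omega_0$. By Lemma \ref{lem:growth}, the first term gains at least $\frac\tau3\log m\ge a2^{j/2}/300$ for some $i$.
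\end{itemize}

This proves (\ref{eq:tal}). Since $\Psi_0(T)\le F_\sigma(T)+\frac32\gamma_1(T,\rho)+\Delta^2/\sigma$, it only remains to absorb the term $L\Delta$. Choose $s,t$ with $\dd(s,t)=\Delta$ and let $\tau=\Delta/32$. If $4\tau>\sigma$, then $\Delta\le\Delta^2/\sigma$. If $\rho(s,t)>\tau$, then $\Delta\le32\gamma_1(T,\rho)$. Otherwise Lemma \ref{lem:growth}, applied to $\{s\}$ and $\{t\}$, gives $\Delta\le LF_\sigma(T)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\gamma_2(T,\dd)=0$, take $Y=M(t)$ for any $t$. Otherwise Proposition \ref{prop:F} gives $F_\sigma(T)>\gamma_2(T,\dd)/(2L)-\gamma_1(T,\rho)$ for large $\sigma$. Now use (\ref{eq:F}) and $H_\sigma\ge0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cont}]
Fix $u<\infty$ and $b>0$, and sample the martingales along deterministic partitions of $[0,u]$ with mesh tending to zero. By continuity, $\sum_k(\xi_k(s)-\xi_k(t))^2\wedge b^2$ tends in probability to $\langle M(s)-M(t)\rangle_u$. So the probability that $D_b\ge\dd/2$ for all pairs has lower limit at least
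\[
\P\big(\langle M(s)-M(t)\rangle_u\ge\tfrac34\dd(s,t)^2\mbox{ for all }s,t\big).
\]
Apply Theorem \ref{thm:main} with the metrics $\dd/2$ and $b\one\{s\ne t\}$, and use $\E\max_tM_u(t)\le\E\max_tM_\infty(t)$. Then let $b\to0$ and $u\to\infty$.
\end{proof}

\subsection{The lower tail}

\begin{proof}[Proof of Theorem \ref{thm:tail}]
We may assume $\P(\Omega_0)>0$. Assumption \ref{ass:A} holds with $\rho=2b\one\{s\ne t\}$, and $\Delta\le2\nu$.

Modify the definition of $F_\sigma$ by allowing only martingales $Y$ whose increments are bounded by $2b-b^2/(\sigma\vee b)$. The choice $Y=M(t)$ is still allowed, and $F_\sigma(A)$ is still monotone. Lemma \ref{lem:growth} remains true for $\sigma\ge b$. Indeed, by Lemma \ref{lem:agg}, aggregation raises the bound on the increments to at most
\[
2b-\frac{b^2}{\sigma}+\frac{(2b)^2}{16\sigma}\le2b-\frac{b^2}{4\sigma}.
\]
The proof of Proposition \ref{prop:F} uses Lemma \ref{lem:growth} only with $\tau\ge\rho(s,t)=2b$. So the proposition holds for the modified functional.

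Take $\sigma=b+\nu/\sqrt x$ and $v=\gamma_2(T,\dd)/L-Lb\log|T|-4\nu^2/\sigma-bx$. Then $v<F_\sigma(T)$, so some $Y$ with increments $|y_k|\le2b$ satisfies (\ref{eq:F}). On $\Omega_0$, by (\ref{eq:huber}),
\[
H_\sigma(M(t)-Y)\ge H_{2\sigma}(Y)-H_\sigma(M(t))\ge\lambda\sum_k\E_{k-1}y_k^2-\frac{\nu^2}{64\sigma},\qquad\lambda:=\frac1{256\sigma}.
\]
Since $\lambda|y_k|\le1$, we have $\E\exp\{-\lambda Y_n-\lambda^2\sum_k\E_{k-1}y_k^2\}\le1$. Hence $Y_n+\lambda\sum_k\E_{k-1}y_k^2\ge-256\sigma x$ outside an event of probability at most $e^{-x}$. On the rest of $\Omega_0$ we get $\max_tM_n(t)\ge v-256\sigma x-\nu^2/(64\sigma)$, which is the claim.
\end{proof}

\section{Proofs of the comparison theorems}

\subsection{Lifting}

The next lemma is a variant of Liu's argument \cite{Liu,vH}. For a random vector $X\in\R^T$ with independent copies $X^{(i)}$, and $\mathbf t\in T^N$, write $\mathbf X_{\mathbf t}=\sum_{i\le N}X^{(i)}_{t_i}$. A {\em type class} is an orbit in $T^N$ under permutations of the $N$ positions.

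\begin{lemma}\label{lem:lift}
Let $X,X'\in\R^T$ be centered. Suppose that $X'$ is Gaussian or that its differences $X'_s-X'_t$ are bounded. Suppose that, for some $\delta\ge0$ and uniformly over type classes $S\subset T^N$,
\[
\E\max_S\mathbf X'\le\E\max_S\mathbf X+N\delta+o(N).
\]
Then $\E\max_t(\theta_t+X'_t)\le\E\max_t(\theta_t+X_t)+\delta$ for all $\theta\in\R^T$.
\end{lemma}

\begin{proof}
Subtracting one fixed coordinate from all coordinates of $X'$ changes none of the expectations. By Gaussian concentration or the bounded differences inequality, $\max_S\mathbf X'$ is then subgaussian around its mean with variance proxy $O(N)$, uniformly in $S$. There are at most $(N+1)^{|T|}$ type classes, and $\sum_i\theta_{t_i}$ takes a constant value $\theta(S)$ on each. Therefore
\begin{align*}
N\,\E\max_t(\theta_t+X'_t)&=\E\max_S\Big\{\theta(S)+\max_{\mathbf t\in S}\mathbf X'_{\mathbf t}\Big\}\le\max_S\Big\{\theta(S)+\E\max_{\mathbf t\in S}\mathbf X'_{\mathbf t}\Big\}+O(\sqrt{N\log N})\\
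&\le N\,\E\max_t(\theta_t+X_t)+N\delta+o(N).
\end{align*}
Divide by $N$ and let $N\to\infty$.
\end{proof}

If $X_t=M_n(t)$, we run the $N$ copies one after another, with all their initial $\sigma$-fields revealed at time zero. Then $\mathbf X$ is the terminal value of a martingale family, and
\begin{equation}\label{eq:add}
D_\sigma(\mathbf s,\mathbf t)^2=\sum_{i\le N}D^{(i)}_\sigma(s_i,t_i)^2 .
\end{equation}
In continuous time we run the copies simultaneously, and the quadratic variations add in the same way.

\subsection{Proof of Theorem \ref{thm:gauss}}

For (i), fix a type class $S$. By (\ref{eq:add}), Assumption \ref{ass:A} holds on $S$ with $\P(\Omega_0)=1$, with the canonical metric of $\mathbf Z$, and with $\rho=b\one\{\mathbf s\neq\mathbf t\}$. Theorem \ref{thm:main} and the Gaussian chaining bound give
\[
\E\max_S\mathbf X\ge\E\max_S\mathbf Z/L-LbN\log|T|.
\]
Now apply Lemma \ref{lem:lift}. Part (ii) follows in the same way from Corollary \ref{cor:cont}. For (iii), apply (ii) to the martingales $t'M$, with $t$ in a finite subset of $\R^d$. This proves the claim for finite maxima of affine functions. Every convex $f$ is an increasing limit of such maxima, so monotone convergence finishes the proof. \qed

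\subsection{Proof of Theorem \ref{thm:bern}}

Call $T\subset\R^I$ {\em homogeneous} if a group acts transitively on $T$ and preserves every $\dd_\sigma$. Let $\Delta$ be the Euclidean diameter of $T$.

\begin{proposition}\label{prop:hom}
Let $T$ be homogeneous. Let $M,M'$ be martingale families whose variations satisfy $D'_\sigma\le\dd_\sigma\le D_\sigma$ almost surely for all $\sigma$. Then $\E\max_tM'_n(t)\le L\{\E\max_tM_n(t)+\Delta\}$.
\end{proposition}

This implies the theorem. Indeed, $R$ is the terminal value of a martingale family whose variation is exactly $\dd_\sigma$, so it can play the role of either $M$ or $M'$. For general $T$, each type class is a homogeneous subset of $(\R^I)^N$ with diameter at most $\sqrt N\Delta$, and it inherits the hypotheses by (\ref{eq:add}). Finally, $D'_\sigma\le\dd_\sigma\le\Delta$ for all $\sigma$ forces
\begin{equation}\label{eq:jump}
|\xi'_k(s)-\xi'_k(t)|\le\sqrt2\,\Delta .
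\end{equation}
So Lemma \ref{lem:lift} applies with $X'=M'_n/L$, $X=M_n$ and $\delta=0$. This gives (i), and it gives (ii) after rescaling $\theta$.

To prove the proposition, assume $|T|\ge2$ and let $\mu$ be the uniform measure on $T$. For $j\in\Z$ put $\varphi_j=4^{-j}\dd_{2^j}^2$. Then $\sqrt{\varphi_j}$ is a metric and is nonincreasing in $j$. The mass $\beta_j(u)=\mu\{s:\varphi_j(s,t)\le u\}$ does not depend on $t$. Define
\[
\ell_j:=\min\{u\ge0:\beta_j(u)\ge e^{-u}\},\qquad\Lambda:=\sum_{j\in\Z}2^j\ell_j .
\]
The sequence $\ell_j$ is positive and nonincreasing, and $\ell_j\le\min\{\log|T|,4^{-j}\Delta^2\}$. Thus $\Lambda<\infty$. The following lemma is proved in Appendix \ref{app:sep}.

\begin{lemma}[Separation]\label{lem:sep}
There are universal constants $c_1,L_1>0$ with the following property. Suppose that $\ell_j\ge L_1$ and $\ell_{j-24}\le2^{36}\ell_j$. Then every $A\subset T$ with $\mu(A)\ge e^{-\ell_j/2}$ contains at least $e^{c_1\ell_j}$ sets, each of mass at least $e^{-L_1\ell_j}$, such that $\varphi_j(s,t)\ge c_1\ell_j$ for $s,t$ in different sets.
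\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:hom}]
\underline{Step 1.} We show that $\E\max_tM'_n(t)\le L\Lambda$.

Let $T_j$ be a maximal subset of $T$ whose distinct points satisfy $\varphi_j>4\ell_j$. The balls $\{\varphi_j\le\ell_j\}$ around its points are disjoint, so $|T_j|\le e^{\ell_j}$. Choose $\pi_jt\in T_j$ with $\varphi_j(t,\pi_jt)\le4\ell_j$. Fix $j_0$ so large that $T_{j_0}$ is a single point $t_0$ and $2^{j_0}\ge\sqrt2\Delta$.

Let $\chi_j$ be the projection of $\R$ onto $[-2^j,2^j]$, and let $a_{jk}=\xi'_k(t)-\xi'_k(\pi_jt)$. By (\ref{eq:jump}),
\[
\xi'_k(t)-\xi'_k(t_0)=\sum_{j\le j_0}\big\{\chi_j(a_{jk})-\chi_{j-1}(a_{j-1,k})\big\}=\sum_{j\le j_0}\big\{\chi_j(a_{jk}-a_{j-1,k})+r_{jk}\big\},
\]
where $r_{jk}$ is defined term by term. We have $|r_{jk}|\le3\cdot2^j$, and $r_{jk}=0$ unless $|a_{jk}|$ or $|a_{j-1,k}|$ exceeds $2^{j-1}$. So
\[
|r_{jk}|\le12\cdot2^{-j}\big(a_{jk}^2\wedge4^j+a_{j-1,k}^2\wedge4^{j-1}\big),\qquad \sum_k\big(|r_{jk}|+\E_{k-1}|r_{jk}|\big)\le L2^j\ell_{j-1}.
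\]
Subtracting conditional means and summing over $k$ gives
\[
M'_n(t)-M'_n(t_0)\le\sum_{j\le j_0}X^j(t)+L\Lambda,
\]
where $X^j(t)$ is the compensated sum over $k$ of $\chi_j(\xi'_k(\pi_{j-1}t)-\xi'_k(\pi_jt))$.

As $t$ varies, there are at most $e^{2\ell_{j-1}}$ such martingales. Their increments are bounded by $2^{j+1}$. Their predictable variations are at most $2\cdot4^j\varphi_j(\pi_{j-1}t,\pi_jt)\le32\cdot4^j\ell_{j-1}$. Hence $\E\exp\{2^{-j-1}X^j(t)\}\le e^{8\ell_{j-1}}$, and $\E\max_tX^j(t)\le20\cdot2^j\ell_{j-1}$. Summing over $j$ completes Step 1.

\underline{Step 2.} We select regular scales.

Write $a_j=2^j\ell_j$, and call $j$ {\em good} if $a_l\le2^{|j-l|/2}a_j$ for all $l$. For any $l$, an index $j$ maximizing $2^{-|j-l|/2}a_j$ is good, and it satisfies $a_l\le2^{-|j-l|/2}a_j$. Thus $\Lambda\le6\sum_{j\ {\rm good}}a_j$. A good $j$ satisfies $\ell_{j-24}\le2^{36}\ell_j$, and $\ell_l\le2^{-(l-j)/2}\ell_j$ for $l>j$.

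Enlarge $L_1$ so that $c_1L_1\ge2048$. The indices with $\ell_j<L_1$ contribute at most $\sum_j2^j\min\{L_1,4^{-j}\Delta^2\}\le L\Delta$. Fix a universal integer $J\ge2$ with $2^{J/2}\ge2L_1$, and split the other good indices into residue classes modulo $J$. It now suffices to prove
\begin{equation}\label{eq:goal}
a_{j_1}+\dots+a_{j_p}\le L\,\E\max_tM_n(t)
\end{equation}
for good indices $j_1>\dots>j_p$ that are at least $J$ apart and have $\ell_{j_i}\ge L_1$.

\underline{Step 3.} We prove (\ref{eq:goal}).

Take $\Omega_0$ of probability one and $c=c_1/6144$. We show by downward induction on $i$ that
\[
\mu(A)\ge e^{-\ell_{j_i}/2}\quad\Longrightarrow\quad F_{4\cdot2^{j_i}}(A)\ge c\,(a_{j_i}+\dots+a_{j_p}).
\]
Let $\sigma=2^{j_i}$, $\ell=\ell_{j_i}$ and $m=\lfloor e^{c_1\ell/1024}\rfloor$, so that $m\ge2$ and $\log m\ge c_1\ell/2048$. Take $m$ of the sets from Lemma \ref{lem:sep}. Between different sets, $D_\sigma\ge\sigma\sqrt{c_1\ell}\ge32\sigma\sqrt{\log m}$.

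If $i<p$, each set has mass at least $e^{-L_1\ell}\ge e^{-\ell_{j_{i+1}}/2}$, and $4\cdot2^{j_{i+1}}\le\sigma$. So the induction hypothesis bounds $F_\sigma$ of each set from below. If $i=p$, we use $F_\sigma\ge0$ instead. Lemma \ref{lem:growth} then adds $\frac\sigma3\log m\ge c\,a_{j_i}$, which completes the induction. Taking $A=T$ and $i=1$ gives (\ref{eq:goal}).
\end{proof}

\section{Proofs of Sections \ref{sec:max} and \ref{sec:vlmc}}

\begin{proof}[Proof of Theorem \ref{thm:max}]
Let $T=\{0,\pm e_1,\dots,\pm e_d\}$, $M(t)=t'M$ and $Z_t=t'N(0,V)$. Let $\dd_V$ be the canonical metric of $Z$, let $\Omega_0$ be the event in Assumption \ref{ass:B}, and put $\nu^2=K^2\bar\sigma^2+\zeta^2$.

Choose a maximal $S\subset T$ whose distinct points satisfy $\dd_V>2K\zeta$. On $\Omega_0$ we have $D_\infty(s,t)\ge\dd_V(s,t)/(2K)$ and $D_\infty(M(t))\le\nu$ for $s,t\in S$. Moreover,
\[
\Gamma\le\E\max_SZ+2K\zeta\sqrt{2\log|T|}\le L\gamma_2(S,\dd_V)+LK\zeta\sqrt{\log(2d)}.
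\]
The lower bound now follows from Theorem \ref{thm:tail}.

For the upper bound, let $V_k=\sum_{i\le k}\E_{i-1}[\xi_i\xi_i']$. Multiply $\xi_k$ by the predictable indicator that $V_k$ satisfies the upper inequalities in (\ref{eq:comp}). This changes nothing on $\Omega_0$. By Freedman's inequality, the modified martingale satisfies
\[
\P\big(|M_n(s)-M_n(t)|>L\sqrt y\,\dd'(s,t)+Ly\,\rho(s,t)\big)\le2e^{-y}\qquad(y>0),
\]
where $\dd'=K\dd_V+\zeta\one\{s\ne t\}$ and $\rho=b\one\{s\ne t\}$. For any process with such increments and $M_n(0)=0$, \cite[Theorem 3.5]{Dirksen} gives, with probability at least $1-e^{-x}$,
\[
\max_t|M_n(t)|\le L\big\{\gamma_2(T,\dd')+\gamma_1(T,\rho)+\sqrt x\,\diam_{\dd'}(T)+x\,\diam_\rho(T)\big\}.
\]
Finally, apply the Gaussian majorizing measure theorem to $KZ_t+\zeta g_t$, with independent standard Gaussians $g_t$. This gives $\gamma_2(T,\dd')\le L\{K\Gamma+\zeta\sqrt{\log(2d)}\}$.
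\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:boot}]
Take $x=\log(4/\delta)$ in Theorem \ref{thm:max}. If $L_0$ is large, then $\|M_n\|_\infty$ lies in the stated interval with probability at least $1-3\delta/4$. Hence ${\rm cv}(\delta)$ lies there too.

Given data in $\Omega_0$, the bootstrap process indexed by $T$ is Gaussian with variances at most $\nu^2$. Its metric is at least $\dd_V/(2K)$ on $S$, and at most that of $KZ_t+\zeta g_t$ on $T$. By the Sudakov--Fernique inequality and Gaussian concentration, it obeys the bounds of Theorem \ref{thm:max} with conditional probability at least $1-2e^{-x}$. The same conclusion follows for $\widehat{\rm cv}(\delta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vlmc}]
Let $\xi_k(w)=n_w^{-1/2}(\one\{X_k=a\}-p_k)\one\{w\mbox{ is a suffix of }X_1^{k-1}\}$. At each time at most one $w\in\mathcal W$ is such a suffix. On the event in the statement, we therefore have $D_\infty(w,w')^2\ge\eta$ for $w\ne w'$, and $D_\infty(M(w))^2\le K$.

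Apply Theorem \ref{thm:tail} with $x=c\log m$ and $b=\sqrt{c/\log m}$. For small $c$, it gives $\max_wM_n(w)\ge\sqrt{\eta\log m}/L$ with the stated probability. It remains to note that $\sqrt{N(w)}\,|\hat p(a|w)-\bar p(a|w)|\ge|M_n(w)|/\sqrt K$ on the same event.
\end{proof}

\section{Proof of the separation lemma}\label{app:sep}

\begin{proof}[Proof of Lemma \ref{lem:sep}]
By scaling take $j=0$. Write $\varphi=\varphi_0$, $\ell=\ell_0$, $\kappa=2^{-36}$ and $\ell'=\ell/\kappa$. The hypothesis gives $\beta_{-24}(\ell')\ge e^{-\ell'}$. Distances in $T$ are measured by $\sqrt\varphi$, and $\ell$ exceeds a large universal constant.

\underline{Case 1:} $\beta_0(\ell/64)\ge e^{-2\ell'}$.

Using a maximal packing, partition $T$ into at most $e^{2\ell'}$ cells of radius at most $\sqrt\ell/4$. Call the intersection of $A$ with a cell heavy if its mass is at least $\frac12\mu(A)e^{-2\ell'}$. The heavy sets carry at least half the mass of $A$.

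Choose a maximal family of heavy sets at mutual distance at least $\sqrt\ell/8$. Every heavy set then lies in the ball of radius $7\sqrt\ell/8$ around the center of a chosen cell. By the definition of $\ell$, such a ball has mass at most $e^{-49\ell/64}$. So the family has at least $\frac12e^{17\ell/64}$ members, and it has the required properties.

\underline{Case 2:} $\beta_0(\ell/64)<e^{-2\ell'}$.

Here we reduce to sparse vectors and separate them by random hashing. By averaging, there is $y\in T$ such that $A'=\{t\in A:\varphi_{-24}(t,y)\le\ell'\}$ has mass at least $e^{-\ell'-\ell/2}$. Let $\mu'=\mu(\cdot\mid A')$. For every $t\in T$,
\begin{equation}\label{eq:spread}
\mu'\{s:\varphi(s,t)\le\ell/64\}\le e^{-\ell'+\ell/2}\le e^{-\ell}.
\end{equation}

For $t\in A'$ let $\tilde t=(t-y)-\chi_{-24}(t-y)$, with $\chi_{-24}$ applied to each coordinate. Then $\tilde t$ has at most $\ell'$ nonzero coordinates, and $\|\tilde t-(t-y)\|_2\le2^{-24}\sqrt{\ell'}=\sqrt\ell/64$. For $s,t\in A'$, the vector $x=\tilde s-\tilde t$ has at most $2\ell'$ nonzero coordinates, and $|x_i|\le|s_i-t_i|$. Hence
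\begin{equation}\label{eq:lip}
\sum_i|x_i|\wedge1\le\sqrt{2\ell'\varphi(s,t)}.
\end{equation}
If $\varphi(s,t)>\ell/64$, then $\sum_ix_i^2\wedge1\ge(\frac18-\frac1{32})^2\ell\ge\ell/128$. Coordinates smaller than $\eta=2^{-23}$ contribute at most $2\ell'\eta^2=\ell/512$ to this sum. So for such a pair, at least $p=\lceil\ell/256\rceil$ coordinates satisfy $|x_i|\ge\eta$.

Let $q=\lceil\ell\rceil$. Independently assign to each $i\in I$ a uniform bucket $b(i)\in\{1,\dots,q\}$ and a uniform weight $\omega_i\in[0,1]$. Define the additive map
\[
\Pi(x)=\Big(\sum_{i:\,b(i)=b}\omega_ix_i\Big)_{b\le q}\in(\R/\Z)^q .
\]
On this torus, let $\|\cdot\|$ be the sum of the distances of the coordinates to zero. We always have $\|\Pi(x)\|\le\sum_i|x_i|\wedge1$.

Suppose that $x$ has $p$ coordinates of size at least $\eta$, and assign their buckets in turn. Each lands in a new bucket with conditional probability at least $1-p/q\ge3/4$. By Hoeffding's inequality they occupy at least $p/2$ buckets, except with probability $e^{-p/8}$.

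Now condition on all the buckets, and on all the weights except that of one large coordinate in each of these occupied buckets. The sums in these buckets are independent, and each is uniform on an interval of length at least $\eta$. So each is at distance at least $\eta/8$ from $\Z$ with probability at least $3/4$. Except with probability $e^{-p/16}$, this happens in at least $p/4$ buckets, and then $\|\Pi(x)\|\ge p\eta/32\ge\kappa\ell$.

Combining this with (\ref{eq:spread}) and averaging over pairs, we can fix $\Pi$ so that
\begin{equation}\label{eq:pairs}
(\mu'\otimes\mu')\big\{(s,t):\|\Pi(\tilde s)-\Pi(\tilde t)\|<\kappa\ell\big\}\le3e^{-\ell/4096}.
\end{equation}

Partition the torus into $2^{40q}$ cubes of side $2^{-40}$. Each has diameter at most $\kappa\ell/8$. Call a cube heavy if its preimage in $A'$ under $t\mapsto\Pi(\tilde t)$ has $\mu'$-mass at least $2^{-40q-1}$. The heavy cubes carry mass at least $1/2$.

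Choose a maximal family of heavy cubes at mutual distance at least $\kappa\ell/8$, and let $m$ be its size. Attach each heavy cube to a chosen cube within distance $\kappa\ell/8$. This gives $m$ groups, each of diameter at most $5\kappa\ell/8$. By the Cauchy--Schwarz inequality and (\ref{eq:pairs}), $1/(4m)\le3e^{-\ell/4096}$.

The preimages of the chosen cubes are the required sets. There are at least $e^{\ell/4096}/12$ of them, and each has $\mu$-mass at least $2^{-40q-1}e^{-\ell'-\ell/2}\ge e^{-L\ell}$. For $s,t$ in different preimages, (\ref{eq:lip}) gives $\kappa\ell/8\le\sqrt{2\ell'\varphi(s,t)}$, that is, $\varphi(s,t)\ge\kappa^3\ell/128$.
\end{proof}

\end{document}
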